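\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ep}{\epsilon}
\newcommand{\bg}{\bar g}
\newcommand{\hg}{\hat g}
\newcommand{\tih}{\tilde h}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbI}{\mathbb I}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\Od}{\mathrm{Od}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}

\begin{document}
\title[Self-force for the Einstein--elastic equations]{The gravitational self-force and the spin--curvature force for solutions of the Einstein--elastic equations}
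\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A small body in a vacuum spacetime is expected to leave its geodesic under two forces: the spin and quadrupole force of Mathisson, Papapetrou and Dixon, and the gravitational self-force of Mino--Sasaki--Tanaka and Quinn--Wald. The usual derivations assume that suitable solutions of Einstein's equations exist. We construct such solutions for a freely rotating elastic body with a free boundary, along a timelike geodesic segment of any length. The material is fixed and only the size of the body tends to zero. We prove the first law for bodies of any shape, and the second for centrally symmetric bodies. The metric is estimated as a weak solution across the surface of the body, using only derivatives along the matter flow. The constraints and compatibility conditions are met by switching gravity on slowly and cancelling the resulting gauge error in advance.
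\end{abstract}
\maketitle

\section{Introduction}
In units with $8\pi G=c=1$, a spacetime containing a single elastic body satisfies
\begin{equation}\label{eq:Einstein}
\Ric(g)-\tfrac12(\tr_g\Ric(g))\,g=T,
\end{equation}
where $T$ is defined as follows. Let $B\subset\bbR^3$ be a bounded connected open set with smooth boundary. Write $\av f$ for the average of $f$ over $B$, and assume $\av y=0$. The relaxed shape of the body is $\ep B$. In coordinates $(t,\xi)$ its motion is a family of embeddings $\phi(t,\cdot)$ of $\ep B$. With $U=(1,\partial_t\phi)$ and $U_a=(0,\partial_a\phi)$, the Lagrangian per unit relaxed volume is
\begin{equation}\label{eq:L}
L(g,\partial_t\phi,\nabla\phi)=-e(C)\sqrt{-g(U,U)},\qquad C_{ab}=g(U_a,U_b)-\frac{g(U_a,U)g(U_b,U)}{g(U,U)}.
\end{equation}
The energy $e$ is any smooth function of a symmetric matrix near $\Id$, independent of $\ep$, with
\[
e(\Id)=1,\qquad De(\Id)=0,\qquad D^2e(\Id)>0.
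\]
The first condition fixes the unit of length, and the rest mass is $m=\ep^3|B|$. We set
\[
\Theta^{\mu\nu}=2\frac{\partial L}{\partial g_{\mu\nu}},\qquad T^{\mu\nu}=\frac{\Theta^{\mu\nu}}{\sqrt{-\det g}\,\det\nabla\phi}\ \text{ in the body},\qquad T=0\ \text{ outside}.
\]
The \emph{Einstein--elastic equations} are \eqref{eq:Einstein} together with the Euler--Lagrange equations for $\phi$ and their natural boundary condition, which is the vanishing of the traction. The action is invariant under reparametrization of the world lines, so the equations for $\phi$ imply $\nabla_\mu T^{\mu\nu}=0$ in distributions.

The body will move in a smooth globally hyperbolic vacuum spacetime with metric $\bg$, whose Cauchy surfaces are diffeomorphic to an open set $\Sigma\subset\bbR^3$. The Schwarzschild and Kerr exteriors are examples. Let $\gamma$ be a timelike geodesic segment with proper time $t\in[0,T_*]$. We use coordinates $(t,\xi)\in\bbR\times\Sigma$ in which the level sets of $t$ are spacelike Cauchy surfaces and $\partial_t$ is timelike, and which near $\gamma=\{\xi=0\}$ are the Fermi coordinates of a parallel frame.\footnote{Let $\mathsf t$ be a Cauchy temporal function \cite{BS} equal to proper time on a slight extension of $\gamma$, and let $t_F$ be Fermi time. Put $t=\mathsf t+\zeta(t_F-\mathsf t)$, where $\zeta$ is a logarithmic cutoff to a thin tube, with $|\xi||d\zeta|$ small. Since $t_F-\mathsf t=O(|\xi|)$, $dt$ is timelike by convexity. Convexity also gives a timelike field $\partial_t$ with $dt(\partial_t)=1$ that extends the Fermi one. Its flow transports a chart of $\{t=0\}$, which can be taken to extend the Fermi chart.} With $r=|\xi|$ and $E_{jk}=R_{0j0k}$, the curvature being evaluated on $\gamma$, one has \cite{LN}
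\begin{equation}\label{eq:Fermi}
\begin{gathered}
\bg_{00}=-1-E_{jk}\xi^j\xi^k+2\varpi(\xi)+O(r^4),\qquad \bg_{0i}=\sigma_i(\xi)+O(r^3),\qquad \bg_{ij}=\delta_{ij}+O(r^2),\\
\varpi(\xi)=-\tfrac16\nabla_lR_{0j0k}\,\xi^j\xi^k\xi^l,\qquad \sigma_i(\xi)=-\tfrac23R_{0jik}\,\xi^j\xi^k .
\end{gathered}
\end{equation}

We now list the expected laws of motion. A prime denotes a derivative in $t$. For a curve $A(t)\in SO(3)$ define the second moment and the spin by
\[
Q^{jk}=\av{(Ay)^j(Ay)^k},\qquad S^{jk}=\av{(Ay)^j(A'y)^k-(Ay)^k(A'y)^j}.
\]
The Mathisson--Papapetrou--Dixon equations for $A$ and for a deviation vector $z(t)\in\bbR^3$ are
\begin{align}
S'&=EQ-QE,\label{eq:spin}\\
\big(z_i'-R_{0jik}Q^{jk}\big)'+E_{ij}z^j&=-\tfrac12R_{i0jk}S^{jk}-\tfrac12\nabla_iR_{0j0k}\,Q^{jk}.\label{eq:MPD}
\end{align}
To state the self-force, let $\delta_\gamma=\delta(\xi)$, and let $\bbI$ be the matrix $(\delta_{\mu\nu})$, which represents $\bg+2\gamma'^\flat\otimes\gamma'^\flat$ on $\gamma$. A \emph{point-mass field} is a distribution $H$, smooth off $\gamma$, that solves the linearized Einstein equations in Lorenz gauge with a unit mass on $\gamma$:
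\begin{equation}\label{eq:H}
(\calP H)_{\mu\nu}:=\Box_{\bg}H_{\mu\nu}+2R_\mu{}^\kappa{}_\nu{}^\lambda H_{\kappa\lambda}=-\bbI_{\mu\nu}\delta_\gamma,\qquad \mathrm{div}_{\bg}\big(H-\tfrac12(\tr_{\bg}H)\bg\big)=0.
\end{equation}
Let $\mathcal O_j$ be the space of functions of degree $j$ in $\xi$ of the form $p/r^{2n+1}$, where $p$ is a homogeneous polynomial in $\xi$ with coefficients smooth in $t$. By Lemma~\ref{lem:sing} below,
\begin{equation}\label{eq:HS}
H=H^S+H^R,\qquad H^R\in C^\infty,\qquad H^S\sim\frac{\bbI}{4\pi r}+H_1+H_2+\cdots,\quad H_j\in\mathcal O_j.
\end{equation}
This determines the Taylor series of $H^R$ on $\gamma$. It is the splitting of Detweiler and Whiting \cite{DW}, and in terms of it the equation of Mino--Sasaki--Tanaka and Quinn--Wald is
\begin{equation}\label{eq:self}
Z_i''+E_{ij}Z^j=\big(\tfrac12\partial_{\xi^i}H^R_{00}-\partial_tH^R_{0i}\big)\big|_{\xi=0}.
\end{equation}
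See \cite{PPV} for its equivalent form with tail integrals. The system \eqref{eq:spin}, \eqref{eq:MPD}, \eqref{eq:self} has a solution on $[0,T_*]$ for all initial values of $A,z,Z$ and their derivatives.

\begin{theorem}\label{thm:main}
Let $K\subset\Sigma$ be a compact neighborhood of $0$ and let $n\geq2$. There is a compact set $K'\supset K$ with the following properties. Point-mass fields exist near $[0,T_*]\times K'$. Let $H$ be any of them, and let $(A,z,Z)$ be any solution of \eqref{eq:spin}, \eqref{eq:MPD}, \eqref{eq:self}. Then for all small $\ep$ the Einstein--elastic equations have a solution $(g_\ep,\phi_\ep)$ on $[0,T_*]\times K$, with $\phi_\ep\in C^n$, and $g_\ep$ of class $W^{2,\infty}$ and $C^n$ up to the surface of the body from both sides, such that:
\begin{enumerate}
\item[(i)] $\|g_\ep-\bg\|_{W^{j,\infty}}=O(\ep^{2-j})$ for $j=0,1,2$, and $\sup_t\|g_\ep-\bg-mH\|_{L^2(K)}=O(m\,\ep^{1/2})$.
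\item[(ii)] $\phi_\ep(t,\ep y)=\ep A(t)y+O(\ep^2)$ in $C^n([0,T_*]\times\overline B)$.
\item[(iii)] The center of rest mass satisfies $\av{\phi_\ep(t,\ep y)}=\ep^2z(t)+O(\ep^3)$.
\item[(iv)] If $B=-B$, then uniformly on $[0,T_*]$
\[
\av{\phi_\ep(t,\ep y)}=\ep^2z(t)+mZ(t)+o(m).
\]
\end{enumerate}
\end{theorem}

For a ball or a cube without spin, $Q$ is a multiple of $\Id$, and the forcing terms in \eqref{eq:MPD} vanish because $\bg$ is Ricci flat. One can then take $z=0$, and the self-force is the leading correction to geodesic motion. The solutions are in wave map gauge relative to $\bg$. The theorem concerns a fixed time interval and the families that we construct. It makes no claim about arbitrary initial data, or about bodies whose mass is comparable to their radius.

Equations \eqref{eq:spin} and \eqref{eq:MPD} go back to \cite{Ma,Pa,Di}, and \eqref{eq:self} to \cite{MST,QW}. Ehlers and Geroch \cite{EG} proved that a family of bodies shrinking to a curve in a suitable sense can only shrink to a geodesic. Gralla and Wald \cite{GW} obtained the spin force and the self-force for families with prescribed asymptotic expansions, and Harte \cite{Ha} derived laws of motion for an extended body in a given solution. These works take the solutions as a hypothesis. On the difficulty of passing to actual solutions, see \cite[\S9.6]{Re}.

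Stuart \cite{St} and Yang \cite{Ya} constructed solutions in which a Klein--Gordon soliton follows a geodesic. Their potential depends on $\ep$, and Yang locates the soliton up to $O(\ep)$, which is larger than both corrections in (iv). Hintz \cite{Hi} glued small Kerr black holes along timelike geodesics in vacuum, a strong field regime that we do not reach. For elastic bodies, Andersson, Oliynyk and Schmidt \cite{AOS} proved short time existence for data that satisfy the constraints and a hierarchy of compatibility conditions, and they point out the difficulty of describing such data. The natural time scale of their theorem is $\ep$, whereas we need $T_*/\ep$ sound crossing times. We know of no earlier proof of \eqref{eq:self} for constructed solutions of Einstein's equations, nor of \eqref{eq:spin}--\eqref{eq:MPD} for constructed material bodies.

Our method comes from the work of Miao and Shahshahani \cite{MS} on hard phase fluids. They put no boundary condition on the geometry. The differentiated field equations are read weakly across the free boundary, only the material derivative is commuted, and the remaining derivatives are recovered on each side from elliptic equations. The matter is described in a parallel frame by its once differentiated equation. We use this scheme, with the metric in place of the curvature, for the following reason. Near a small body a spatial derivative costs $\ep^{-1}$, but a material derivative costs nothing, so the scheme gives estimates that are uniform in $\ep$. Related linear theory is in \cite{Ko,AO,AOS}. The rescaling in Fermi coordinates is as in \cite{Ya}. The separate treatment of rigid motions has a static counterpart in \cite{ABS}, and the cancellations in Section~\ref{sec:motion} follow the ideas of \cite{Ha,Gr}.

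\subsection{Equations in the rotating frame and the outline of the proof}\label{subsec:eqs}
Fix $t_0<t_1<t_2<0$ close to $0$, and put $I=[t_0,T_*]$ and $I_0=[t_0,t_1]$. Choose compact sets $K\subset K_1\subset K'$ such that causal curves in $I\times\Sigma$ which meet $I\times K$ stay over the interior of $K_1$, and those which meet $I\times K_1$ stay over the interior of $K'$. These properties persist for metrics uniformly close to $\bg$. Place a neighborhood of $K'$ in a large flat torus $\bbT$ and extend $\bg$ to $I\times\bbT$, keeping the convex conditions $\bg_{00}<0$ and $(\bg_{ij})>0$. The extension is vacuum near $I\times K'$.

We rescale by $\tau=t/\ep$, $x=\xi/\ep\in\bbT_\ep=\ep^{-1}\bbT$, and $\varphi(t,y)=\ep^{-1}\phi(t,\ep y)$. Components of tensors and Christoffel symbols always refer to $(t,\xi)$. The derivatives $\partial_\mu,\partial_\nu$ and $\partial_i,\partial_j,\partial_l$ refer to $(\tau,x)$, and $\partial_t$ is taken at fixed $x$. The derivatives $\partial_\alpha,\partial_\beta$ and $\partial_a,\partial_b$ refer to $(\tau,y)$, and a prime is the $t$ derivative at fixed $y$.

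Let $\chi(t)$ be smooth, with $\chi=0$ for $t\le t_2$ and $\chi=1$ near $[0,T_*]$. We solve on $I$ a system which agrees with the reduced Einstein--elastic equations for $t\geq0$. Write $g=\bg+h$. The body moves in the metric $\hg=\eta+\chi(g-\eta)$, where $\eta$ is the Minkowski metric, and from now on $L,\Theta,T$ are formed with $\hg$. With $P^\alpha=\partial L/\partial(\partial_\alpha\varphi)$, the equation of the body is
\begin{equation}\label{eq:body}
\partial_\alpha P^\alpha=\calF:=\tfrac12\Theta^{\mu\nu}\nabla_x\hg_{\mu\nu}+\ep^2b(t)y+\ep^3b_0(t)+\ep^4|B|b_1(t),
\end{equation}
with the natural boundary condition. The matrix $b$ and the vectors $b_0,b_1$ are supported in $(t_1,t_2)$, and serve to launch the body.

Put $v=\ep\varphi'$, and let $\mathsf s$ stand for any component of $\hg-\eta$, $\nabla\varphi^T\nabla\varphi-\Id$ or $v\otimes v$. Since $C-\Id=O(\mathsf s)$ and $De(\Id)=0$, differentiating \eqref{eq:L} gives
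\begin{equation}\label{eq:Taylor}
P^0_i=v_i+\hg_{0i}+O(\mathsf s\,v)+O(\mathsf s\,(\hg-\eta)),\qquad \Theta^{00}-1,\ \ \Theta^{0i}-v^i,\ \ \Theta^{ij}=O(\mathsf s).
\end{equation}
Each remainder is a sum of the indicated factors times smooth functions of $(\hg,v,\nabla\varphi)$. Covariance of $L$ under rotations gives, for every antisymmetric matrix $\omega$,
\begin{equation}\label{eq:rot}
P^\alpha\cdot\omega\,\partial_\alpha\varphi=\Theta^{\mu j}(\hg-\eta)_{\mu k}\,\omega_{kj}.
\end{equation}

We look for $\varphi=A(t)(y+w)$. Let $\Omega=A^TA'$ and $q=A^Tv=\ep(w'+\Omega(y+w))$, and let $\mathsf g$ be $\hg$ written in the frame rotated by $A$. Then $L=L(\mathsf g,q,\Id+\nabla w)$. With $p^\alpha=A^TP^\alpha$, equation \eqref{eq:body} becomes
\begin{equation}\label{eq:calE}
\calE:=\partial_\alpha p^\alpha-f=0,\qquad f=A^T\calF-\ep\Omega p^0 .
\end{equation}
We regard $\calE$ as the functional $\psi\mapsto\int_B(\ep p^{0\prime}-f)\cdot\psi-p^a\cdot\partial_a\psi$ on $H^1(B)$, so that \eqref{eq:calE} contains the boundary condition. Its material derivative is
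\begin{equation}\label{eq:calE'}
\begin{gathered}
\calE'=-\partial_\alpha\big(a^{\alpha\beta}\partial_\beta w'-n^\alpha\big)-f',\\
a^{\alpha\beta}=-\frac{\partial^2L}{\partial(\partial_\alpha w)\,\partial(\partial_\beta w)},\qquad n^\alpha=\partial_{\mathsf g}p^\alpha\cdot\mathsf g'+\ep\,\partial_qp^\alpha\cdot(\Omega(y+w))'.
\end{gathered}
\end{equation}
At $(\mathsf g,q,\nabla w)=(\eta,0,0)$ we have $a^{00}=-\Id$, $a^{0b}=0$ and $a^{ab}=a_0^{ab}$, where $a_0^{ab}\partial_bu\cdot\partial_au=4D^2e(\Id)[\sym\nabla u,\sym\nabla u]$.

For the metric, let $V^\kappa=g^{\mu\nu}(\Gamma-\bar\Gamma)^\kappa_{\mu\nu}$. We impose
\begin{equation}\label{eq:reduced}
\Ric(g)-\tfrac12\mathcal L_Vg-\Ric(\bg)=\chi\big(T-\tfrac12(\tr_gT)g\big),
\end{equation}
with indices lowered by $g$. We use $\calP$ for $-2$ times the linearization of the left side at $\bg$, in agreement with \eqref{eq:H}. After rescaling, \eqref{eq:reduced} reads
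\begin{equation}\label{eq:wave}
\partial_\mu(g^{\mu\nu}\partial_\nu h)=\ep\,c\cdot(\partial h,\ep h)+F,\qquad F=-2\ep^2\chi\big(T-\tfrac12(\tr_gT)g\big),
\end{equation}
where $c$ is a smooth function of $(t,\xi,h,\ep^{-1}\partial h)$. If \eqref{eq:body} and \eqref{eq:reduced} hold and $g\in W^{2,\infty}$, the contracted Bianchi identity gives, near $I\times K'$,
\begin{equation}\label{eq:V}
\Box_gV+\Ric(g)V=-2\mathcal J,\qquad \mathcal J^\nu=\chi'T^{0\nu}+\chi(\Gamma-\hat\Gamma)^\mu_{\mu\kappa}T^{\kappa\nu}+\chi(\Gamma-\hat\Gamma)^\nu_{\mu\kappa}T^{\mu\kappa}.
\end{equation}
Here we used that the launching forces vanish on the support of $\chi$.

The source $\mathcal J$ vanishes for $t\geq0$. Let $W$ be the solution of \eqref{eq:V} that vanishes for $t\ge0$. We will choose the data at $t_0$ so that $V$ has the same Cauchy data as $W$. Then $V=W$, and \eqref{eq:Einstein} holds for $t\geq0$. At $t_0$ the body is at rest and does not gravitate, so there are no compatibility conditions to check.

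Section~\ref{sec:linear} proves uniform linear estimates. Section~\ref{sec:iteration} solves the system by a fixed point argument. There the infinitesimal rigid motions, which the elastic energy does not control, are estimated from the balance of momentum and angular momentum. Section~\ref{sec:motion} expands $h$ on the body and derives the laws of motion.

\subsection{The initial data}\label{subsec:data}
In this subsection we use the variables $(t,\xi)$, and write $u[t]=(u,\partial_tu)(t)$.

\begin{lemma}\label{lem:sing}
Let $\mathcal W$ be $\Box_{\bg}$ on tensors plus a smooth term of order zero, and let $\mathsf f(t)$ be smooth. There is $u^S\sim\mathsf f/(4\pi r)+u_1+u_2+\cdots$, with $u_j\in\mathcal O_j$, such that $\mathcal Wu^S+\mathsf f\delta_\gamma$ is smooth. The expansion may be differentiated, and $u^S$ vanishes on time intervals where $\mathsf f$ does. Any solution of $\mathcal Wu=-\mathsf f\delta_\gamma$ that is smooth off $\gamma$ differs from $u^S$ by a smooth tensor.
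\end{lemma}
\begin{proof}
The space $\mathcal O_j$ is spanned by $r^j$ times the spherical harmonics of degree $l\equiv j+1$ mod $2$. On such a function $r^2\Delta$ is multiplication by $j(j+1)-l(l+1)$. So $\Delta:\mathcal O_j\to\mathcal O_{j-2}$ is bijective for $j\ge1$. By \eqref{eq:Fermi}, the Taylor series of $\mathcal W-\Delta$ maps $\mathcal O_j$ into the spaces $\mathcal O_k$ with $k\geq j$. Solve for $u_1,u_2,\dots$ in turn, take a Borel sum, and cut off near $\gamma$. The last claim follows from propagation of singularities, as $\gamma$ contains no null segment.
\end{proof}

For small Cauchy data $\mathbf h$ at $t_0$, let $\mathcal V(\mathbf h)=V[t_0]$, with $\partial_t^2h$ computed from \eqref{eq:reduced}. Split $\mathcal V=\mathcal V_1+\mathcal N$ into its linear part and the rest. Put $\mathbf H^l=H^l(\bbT)\times H^{l-1}(\bbT)$. For $l\geq3$ we have $\|\mathcal N(\mathbf h)\|_{\mathbf H^l}\lesssim\|\mathbf h\|^2_{\mathbf H^{l+1}}$.

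\begin{lemma}\label{lem:inverse}
There is a linear map $\mathcal R$, bounded from $\mathbf H^l$ to $\mathbf H^{l+1}$ for every $l\geq1$, such that $\mathcal V_1\mathcal R\mathbf W=\mathbf W$ on $K'$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the linearization of the constraint map at the data induced by $\bg$ on $\{t_0\}\times\bbT$. It acts on the variations of the induced metric and of the second fundamental form. We use two standard facts \cite{Mo,CD}. First, $\mathcal C_0=\mathcal C\circ\mathrm{diag}((1-\Delta)^{-1},(1-\Delta)^{-1/2})$ has order zero and surjective principal symbol. Second, the equation $\mathcal C^*u=0$ expresses all second derivatives of $u$ through $u$ and $\nabla u$, so a solution which vanishes on an open set is zero.

Thus $\mathcal C_0\mathcal C_0^*$ is elliptic, its kernel is the finite dimensional space $\ker\mathcal C^*\subset C^\infty$, and $\mathcal C$ has a right inverse on $(\ker\mathcal C^*)^\perp$ which maps $H^{l-1}$ to $\mathbf H^{l+1}$ for all $l$. By the second fact, any source can be made orthogonal to $\ker\mathcal C^*$ by a finite rank smooth correction supported in a ball disjoint from $K'$. Hence $\mathcal C$ has a right inverse near $K'$.

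In the vacuum region, the linearization of \eqref{eq:reduced} at $t_0$ equates the linearized constraints with $\frac12(\mathcal L_V\bg-(\mathrm{div}\,V)\bg)(\mathbf n,\cdot)$, where $\mathbf n$ is the unit normal. This expression is an invertible matrix times $\partial_tV$, plus a first order spatial operator applied to $V$. Evaluate it on $\mathbf W=(W_0,W_1)$ and apply the right inverse. With $h_{0\mu}=0$, the result determines $h_{ij}$ and $\partial_th_{ij}$. The linearized $V$ is an invertible matrix times $\partial_th_{0\mu}$ plus terms already chosen, so we can arrange $V=W_0$. Then $\partial_tV=W_1$ on $K'$.
\end{proof}

Let $W^{(1)}$ solve $(\Box_{\bg}+\Ric(\bg))W^{(1)}=-2\chi'\delta_\gamma\,\partial_t$ and vanish for $t\geq0$. By Lemma~\ref{lem:sing} it is smooth on $I_0\times\bbT$. Consider
\begin{equation}\label{eq:Hchi}
\calP H=-\chi\bbI\delta_\gamma\qquad\text{on }I\times\bbT .
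\end{equation}
The linearized gauge vector of a solution satisfies the same equation as $W^{(1)}$ near $I\times K'$. So the solution with data $\mathcal R(W^{(1)}[t_0])$ is a point-mass field near $[0,T_*]\times K_1$. As $K$ is arbitrary, this proves the existence of point-mass fields claimed in the theorem.

Now let $H$ be the given field. From here on $H^S$ denotes the singular part given by Lemma~\ref{lem:sing} for \eqref{eq:Hchi}. Extend the Cauchy data of $H-H^S$ smoothly from $\{0\}\times K'$ to $\bbT$, and solve \eqref{eq:Hchi} in both time directions. We keep the name $H=H^S+H^R$ for the result. It is unchanged on $[0,T_*]\times K_1$, and by finite speed of propagation
\begin{equation}\label{eq:V1}
\mathcal V_1(H[t_0])=W^{(1)}[t_0]\qquad\text{on }K_1.
\end{equation}
The initial condition for the nonlinear problem will be
\begin{equation}\label{eq:data}
h[t_0]=mH[t_0]+\mathcal R\big((W-mW^{(1)})[t_0]-\mathcal N(h[t_0])\big).
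\end{equation}
By \eqref{eq:V1} it implies $V[t_0]=W[t_0]$ on $K_1$.

Finally we extend $A,z,Z$ smoothly to $I$, so that $(A,z,Z)=(\Id,0,0)$ near $I_0$ and
\begin{align}
&\av{Ay\times(A''+\chi EA-b)y}=0,\label{eq:Achi}\\
&\big(z'+\chi\av{\sigma(Ay)}\big)'+\chi Ez=\chi\av{(A'y)^j\nabla\sigma_j(Ay)+\nabla\varpi(Ay)}+b_0,\label{eq:zchi}\\
&\big(Z'+\chi H^R_{0\cdot}\big)'+\chi EZ=\tfrac12\chi\nabla_\xi H^R_{00}+b_1 .\label{eq:Zchi}
\end{align}
For $t\geq0$ these are \eqref{eq:spin}, \eqref{eq:MPD}, \eqref{eq:self}. Only \eqref{eq:MPD} needs a computation. We have $\av{(Ay)^k(A'y)^j}=\frac12(Q'+S)^{kj}$, and the Bianchi identities give
\[
\partial_{\xi^i}\sigma_j-\partial_{\xi^j}\sigma_i=2R_{0kij}\xi^k,\qquad R_{0kij}S^{kj}=-\tfrac12R_{i0jk}S^{jk},\qquad \nabla_jR_{0k0i}=\nabla_iR_{0k0j}-R'_{0kij}.
\]
Therefore
\begin{align*}
\av{(A'y)^j\nabla_i\sigma_j}-\av{\sigma_i}'&=-\tfrac12R_{i0jk}S^{jk}+R_{0jik}Q'^{jk}+\tfrac23R'_{0jik}Q^{jk},\\
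\av{\nabla_i\varpi}&=-\tfrac12\nabla_iR_{0j0k}Q^{jk}+\tfrac13R'_{0jik}Q^{jk},
\end{align*}
and the sum yields \eqref{eq:MPD}. To obtain the extension, solve \eqref{eq:Achi}--\eqref{eq:Zchi} backward, without $b,b_0,b_1$, to a time slightly before $t_2$. Continue $A,z,Z$ in any smooth way to $(\Id,0,0)$. For $t<t_2$ put $b_0=z''$ and $b_1=Z''$. Put $b=A''$ on the arbitrary part, and cut it off before $t_2$ on an interval where $\av{Ay\times A''y}=0$.

\section{A Priori Estimates and Linear Theory}\label{sec:linear}
The metric and the body are covered by one linear statement. The variable is $y$, and the domain $\mathcal U$ is either $\bbT_\ep$ or $B$. Correspondingly, let
\begin{align*}
\mathcal H^l&=H^l(B)\oplus H^l(\bbT_\ep\setminus\overline B),& Du&=(\ep u',\nabla u,\ep u)&&\text{on }\bbT_\ep,\\
\mathcal H^l&=H^l(B),& Du&=(\ep u',\nabla u,u)&&\text{on }B.
\end{align*}
Let $\underline Du$ consist of the last two entries of $Du$. Gradients are taken in distributions on $\mathcal U$, so $\underline Du\in L^2$ excludes a jump of $u$ at $\partial B$. For an integer $s\geq2$ define, at each time,
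\[
\|u\|_X=\sum_{j\leq s}\|u^{(j)}\|_{\mathcal H^{s-j}},\qquad \|u\|_{X_+}=\|u\|_X+\|u'\|_X,
\]
where $u^{(j)}$ is the $j$th derivative in $t$ at fixed $y$. We write $u\in X$ if the norm is essentially bounded on $I$, and $X^s$ when we need to display $s$.

Multiplication maps $\mathcal H^{l_1}\times\mathcal H^{l_2}$ to $\mathcal H^l$ if $l\le l_1,l_2$ and $l_1+l_2\geq l+2$. Hence $X$ and $X_+$ are algebras, with the usual estimates for composition with smooth functions. A \emph{multiplier} is the sum of an element of $X$ and a function with bounded $(t,y)$ derivatives up to order $s$. It is called \emph{bounded} if these bounds are uniform in $\ep$. The scaled Sobolev inequality $\|u\|_{L^6}\lesssim\|\underline Du\|_{L^2}$ shows that, for balls $\mathcal O$ of fixed radius,
\begin{equation}\label{eq:local}
\|u\|_{X(\mathcal O)}\lesssim\|\underline Du\|_X,\qquad\text{and hence}\qquad\|uu_1\|_X\lesssim\|\underline Du\|_X\|u_1\|_X .
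\end{equation}

We study
\begin{equation}\label{eq:lin}
-\partial_\alpha\big(a^{\alpha\beta}\partial_\beta u+f^\alpha\big)+\Pi^*\Pi u=f^\flat+\ep f^\sharp,
\end{equation}
tested against all of $H^1(\mathcal U)$. The source $f^\flat$ is supported in a fixed ball. On $\bbT_\ep$ we take $\Pi u=\ep u$. On $B$ we take
\[
\Pi u=\Pi_wu:=\Big(\int_Bu,\ \int_B(y+w)\times u\Big)\in\bbR^6,
\]
where $\|w\|_{X_+}$ is small. We assume that $a^{\alpha\beta}=(a^{\beta\alpha})^T$, that $a$ and $a'$ are bounded multipliers, that $-a^{00}$ is uniformly positive, and that $a^{ab}-a_0^{ab}$ is small in $\mathcal H^s$. On $B$, $a_0$ is the tensor defined after \eqref{eq:calE'}. On $\bbT_\ep$ it is scalar and uniformly elliptic, with uniformly bounded derivatives. Using Korn's inequality on $B$, we have in both cases
\begin{equation}\label{eq:coercive}
\int a^{ab}\partial_bu\cdot\partial_au+\|\Pi u\|^2\simeq\|\underline Du\|_{L^2}^2 .
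\end{equation}

\begin{proposition}\label{prop:lin}
Let $f^\alpha,f^\flat\in X_+$ and $f^\sharp\in X$ vanish near $t_0$. Then \eqref{eq:lin} has a solution that vanishes near $t_0$ and satisfies, uniformly in $\ep$,
\[
\|Du(t)\|_X\lesssim\int_{t_0}^t\big(\|f^\alpha\|_{X_+}+\|f^\flat\|_{X_+}+\|f^\sharp\|_X\big)\,dt.
\]
It is unique among such solutions with $Du,Du'\in L^\infty L^2$. The same holds if $\ep c^\alpha u$ is added to $f^\alpha$ and $c\cdot Du$ to $f^\sharp$, where $c^\alpha,c^{\alpha\prime},c$ are multipliers. The constant then depends on their norms.
\end{proposition}

The proof is in Subsection~\ref{subsec:linproof}.

\subsection{Elliptic estimates}
\begin{lemma}\label{lem:elliptic}
{\rm(a)} If $u\in H^1(\mathcal U)$ solves $-\partial_a(a^{ab}\partial_bu+G^a)=G$ weakly and $1\le l\le s$, then
\[
\|\nabla u\|_{\mathcal H^l}\lesssim\|\nabla u\|_{L^2}+\|G^a\|_{\mathcal H^l}+\|G\|_{\mathcal H^{l-1}}.
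\]
{\rm(b)} If $u(t)\in H^1(\mathcal U)$ solves $-\partial_a(a^{ab}\partial_bu+f^a)+\Pi^*\Pi u=f^\flat+\ep f^\sharp$ for each $t$, then
\[
\|\underline Du\|_X\lesssim\|f^a\|_X+\|f^\flat\|_X+\|f^\sharp\|_X.
\]
On $\bbT_\ep$ the term $\Pi^*\Pi u$ may be omitted if $u$ is supported in a fixed ball.
\end{lemma}
\begin{proof}
For $a=a_0$, the local form of (a) is the classical $H^{l+1}$ regularity of coercive systems with smooth coefficients, in the interior, at a smooth boundary with the natural condition, and on the two sides of a smooth interface \cite[Chapter~4]{Mc}. Apply it to $u$ minus its mean on the sets of a uniformly locally finite cover, and sum the squares. It follows that $1-\partial_aa_0^{ab}\partial_b$ is uniformly invertible from $\{u\in H^1:\nabla u\in\mathcal H^l\}$ onto the functionals $\partial_aG^a+G$. A Neumann series gives the same for $a$, and uniqueness in $H^1$ shows that $\nabla u\in\mathcal H^l$. Now move $(a-a_0)\nabla u$ into $G^a$ and absorb it.

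For (b), testing with $u$ and using \eqref{eq:coercive} bounds $\underline Du$ in $L^2$, and (a) then bounds it in $\mathcal H^s$. By difference quotients, $u^{(j)}$ solves an equation of the same form. Its commutator terms contain only $u^{(i)}$ with $i<j$, and are bounded in $\mathcal H^{s-j}$ by the product rule above. Induct on $j$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lin}}\label{subsec:linproof}
\textbf{Step 1: the energy.} Test \eqref{eq:lin} with $u'$. By symmetry the terms with $a^{0b}$ and $a^{b0}$ cancel, up to terms containing $a'$. Hence
\begin{multline*}
\frac{d}{dt}\Big[\frac12\int\big(-\ep^2a^{00}u'\cdot u'+a^{ab}\partial_bu\cdot\partial_au\big)+\frac12\|\Pi u\|^2+\int\big(f^a\cdot\partial_au-f^\flat\cdot u\big)\Big]\\
\lesssim\|Du\|_{L^2}^2+\|(f^{\alpha\prime},f^{\flat\prime},f^\sharp)\|_{L^2}\|Du\|_{L^2}.
\end{multline*}
For $f^\flat$ we used its support and the Sobolev inequality. Since the sources vanish initially, Gronwall's inequality gives
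\begin{equation}\label{eq:energy}
\|Du(t)\|_{L^2}\lesssim\int_{t_0}^t\|(f^{\alpha\prime},f^{\flat\prime},f^\sharp)\|_{L^2}.
\end{equation}
This proves uniqueness, also with the additional terms.

\textbf{Step 2: higher derivatives.} Assume that $Du\in X_+$. For $j\le s$, $u^{(j)}$ solves \eqref{eq:lin} with the sources $f^{\sharp(j)}$ and
\[
f_j^\alpha=f^{\alpha(j)}+\sum_{i\geq1}\binom ji a^{\alpha\beta(i)}\partial_\beta u^{(j-i)},\qquad f_j^\flat=f^{\flat(j)}-\sum_{i\geq1}\binom ji(\Pi^*\Pi)^{(i)}u^{(j-i)}.
\]
Let $\mathcal I(t)$ be the integral in the proposition plus $\int_{t_0}^t\|Du\|_X$. As $a'$ is a bounded multiplier, $\int_{t_0}^t\|(f_j^{\alpha\prime},f_j^{\flat\prime})\|_{\mathcal H^{s-j}}\lesssim\mathcal I$. So \eqref{eq:energy} gives $\|Du^{(j)}\|_{L^2}\lesssim\mathcal I$. Integration in time also bounds $f_j^\alpha,f_j^\flat$ in $\mathcal H^{s-j}$, and $f^{\sharp(j)}$ in $\mathcal H^{s-j-1}$ for $j<s$, by $\mathcal I$.

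The term with $\alpha=0$ in the equation for $u^{(j)}$ equals $-\ep(a^{0\beta}\partial_\beta u^{(j+1)}+f^0_{j+1})$. Thus Lemma~\ref{lem:elliptic}(a) yields
\[
\|Du^{(j)}\|_{\mathcal H^l}\lesssim\|Du^{(j)}\|_{\mathcal H^{l-1}}+\|Du^{(j+1)}\|_{\mathcal H^{l-1}}+\mathcal I,\qquad l\geq1,\quad j+l\leq s.
\]
Induction on $l$ gives $\|Du\|_X\lesssim\mathcal I$, and Gronwall's inequality gives the estimate.

\textbf{Step 3: existence.} Convolve $a$, $w$ and the sources in $t$ with a one-sided mollifier. This preserves the hypotheses, and all time derivatives of $a$ become bounded functions. Step 1 then applies to all time derivatives of the Galerkin approximations. It produces a solution with $Du^{(j)}\in L^\infty L^2$ for every $j$. The elliptic induction of Step 2 gives $Du\in X_+$, so the estimate holds uniformly, and we pass to a weak limit. Finally, $\|\ep c^\alpha u\|_{X_+}+\|c\cdot Du\|_X\lesssim\|Du\|_X$, so Picard iteration handles the additional terms. \qed

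\section{The Iteration}\label{sec:iteration}
Fix a large integer $s$. On the initial interval we also use the unscaled norms
\[
|u|_l=\sum_{j\le l}\|\partial_t^ju\|_{L^\infty(I_0;H^{l-j}(\bbT))},\qquad\text{so that}\qquad\|Du\|_{X^l}\lesssim\ep^{-1/2}|u|_{l+1}\quad\text{on }I_0 .
\]
By integrating a cut-off rotation field, choose smooth diffeomorphisms $\Psi_t$ of $\bbR^3$ with $\Psi_t=A(t)$ near $\overline B$, and $\Psi_t=\mathrm{id}$ for $t\in I_0$ and outside a fixed ball. Extend functions on $B$ to compactly supported functions by a fixed Sobolev extension operator. For small $w$, put
\[
x=\Phi(t,y)=\Psi_t(y+w(t,y)).
\]
Then $\Phi=\varphi$ on $B$. Fix $R_0$ so that $B$, the body, and the support of $\Phi-\mathrm{id}$ lie in $\{|x|<R_0/2\}$. We identify functions of $x$ and of $y$ through $\Phi$, and all $X$ norms are taken in $y$. Write $\partial_i=\Lambda_i^a\partial_a$, $\partial_tu=u'+\beta^a\partial_au$ and $J=\det\nabla\Phi$. Then, in distributions,
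\begin{equation}\label{eq:Piola}
J\partial_iu=\partial_a(J\Lambda^a_iu),\qquad J\partial_tu=(Ju)'+\partial_a(J\beta^au).
\end{equation}
Let $\mathsf d$ range over $\partial_t,\partial_{x^1},\partial_{x^2},\partial_{x^3}$, and put $Y(h)=\|Dh\|_X+\sum_{\mathsf d}\|D\mathsf dh\|_X$.

\begin{proposition}\label{prop:exist}
For small $\ep$, the system \eqref{eq:body}, \eqref{eq:wave}, \eqref{eq:data} has a solution on $I$ with $w=0$ on $I_0$ and
\[
\|Dw\|_{X_+}\lesssim\ep,\qquad Y(h)+\|Dh\|_{X_+}+\|DW\|_X\lesssim\ep^2,\qquad |h|_{s+2}+|W|_{s+1}\lesssim\ep^{5/2}.
\]
The part $w^\perp$ of $w$ that is $L^2$ orthogonal to the infinitesimal rigid motions satisfies $\|\underline Dw^\perp\|_X\lesssim\ep^2$. The Einstein--elastic equations hold on $[0,T_*]\times K$.
\end{proposition}

Let $M(t)=\lambda e^{\lambda(t-t_0)}$, where $\lambda\geq1$ will be chosen large. Let $\mathcal B$ be the convex set of pairs $(w,k)$ of functions of $(t,y)$, on $B$ and $\bbT_\ep$ respectively, such that
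\begin{equation}\label{eq:set}
\ep^{-1}\|Dw\|_{X_+}+\ep^{-2}\|Dk\|_{X_+}\leq M,\qquad \|\sym\nabla w\|_X\le\ep,\qquad w|_{I_0}=0,\qquad |k|_{s+2}\leq\ep^2.
\end{equation}
Such a pair defines $\varphi$ and $h=k\circ\Phi^{-1}$. We construct a map $(w,k)\mapsto(\tilde w,\tih\circ\Phi)$ of $\mathcal B$ to itself. In this section $\ep$ is small depending on $\lambda$. Implicit constants are independent of both unless we say otherwise.

The following bounds come directly from \eqref{eq:set}, \eqref{eq:Fermi} and \eqref{eq:local}. The functions $J,\Lambda,\ep\beta,g,\ep^{-1}\partial g,c$, their primes, and $\beta$ are bounded multipliers, and $\beta'$ is a multiplier of norm $O(M)$. So $J\partial_\mu g^{\mu\nu}\partial_\nu$, written in $y$, satisfies the hypotheses of Section~\ref{sec:linear}. On $B$,
\begin{equation}\label{eq:bounds}
\begin{gathered}
\|\hg-\eta\|_{X_+}+\|\partial\hg\|_{X_+}\lesssim\ep^2M,\qquad\|\hg''\|_X\lesssim\ep M,\\
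\|v\|_X+\|\mathsf s\|_X\lesssim\ep,\qquad\|v'\|_X+\|\mathsf s'\|_X\lesssim\ep M .
\end{gathered}
\end{equation}
The first line also holds for $g$. With \eqref{eq:Taylor} this gives
\begin{equation}\label{eq:F}
JF=-\ep^2\chi\big(\bbI+O_{X_+}(\ep M)\big)1_B,\qquad\|\mathcal J\|_{X_+}\lesssim1 .
\end{equation}

\subsection{The metric}
Write the second derivatives of $g$ in \eqref{eq:V} in divergence form. The equation for $W$ becomes
\[
\partial_\mu(g^{\mu\nu}\partial_\nu W+\ep c^\mu W)+\ep\tilde c\cdot DW=-2\ep^2\mathcal J,
\]
where $c^\mu,c^{\mu\prime},\tilde c$ are bounded multipliers. Proposition~\ref{prop:lin}, applied backward from $t=0$, gives $W$ with $\|DW\|_X\lesssim\ep^2$. On $I_0$ this bounds $\|\partial_t^jW\|_{H^1(\bbT)}+\|\partial_t^{j+1}W\|_{L^2(\bbT)}$ by $C\ep^{5/2}$ for $j\le s$. There the equation is homogeneous and $|h|_{s+2}\le\ep^2$, so elliptic regularity on $\bbT$ gives $|W|_{s+1}\lesssim\ep^{5/2}$.

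Let $\tih[t_0]$ be the right side of \eqref{eq:data}, and let $\tih$ solve the linear equation
\begin{equation}\label{eq:htilde}
\partial_\mu(g^{\mu\nu}\partial_\nu\tih)=\mathcal G:=\ep\,c\cdot(\partial\tih,\ep\tih)+F .
\end{equation}

\begin{lemma}\label{lem:metric}
We have $|\tih|_{s+2}\lesssim\ep^{5/2}$ and $\|D\tih\|_{X_+}\lesssim Y(\tih)\lesssim\ep^2\big(1+\int_{t_0}^tM\big)$.
\end{lemma}
\begin{proof}
The data are $O(\ep^{5/2})$ in $\mathbf H^{s+2}$, and $F=0$ on $I_0$. The standard theory of linear wave equations on $\bbT$ gives the first bound, and hence $Y:=Y(\tih)\lesssim\ep^2$ on $I_0$. We apply Proposition~\ref{prop:lin} after multiplying the unknowns by a cutoff in $t$ that rises from $0$ to $1$ within $I_0$. The cutoff contributes $O(\ep^2)$ to the estimates. This first gives a solution with $D\tih\in X$.

The function $\tih$ has no jump at $\partial B$. Neither has its conormal derivative, because $\mathcal G$ is a function. So $\mathsf d\tih$ has no jump, and it lies in the uniqueness class of Proposition~\ref{prop:lin}. It solves, weakly across the surface,
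\begin{equation}\label{eq:dh}
\partial_\mu\big(g^{\mu\nu}\partial_\nu\mathsf d\tih+(\mathsf dg^{\mu\nu})\partial_\nu\tih\big)=\mathsf d\mathcal G.
\end{equation}
By \eqref{eq:Piola}, equations \eqref{eq:htilde} and \eqref{eq:dh} form a system for $(\tih,\mathsf d\tih)$ of the kind in the last part of Proposition~\ref{prop:lin}, with multipliers depending on $\ep$. Hence $Y$ is finite. The identity $\tih'=\partial_t\tih+\Phi'\cdot\nabla_x\tih$ gives $\|D\tih\|_{X_+}\lesssim Y$.

For the uniform bound we sort the sources. The divergence terms in \eqref{eq:dh}, namely $(\mathsf dg)\partial\tih$, $J\Lambda\mathcal G$ and $J\beta\mathcal G$, are $O_{X_+}(Y+\ep^2M)$. They are of type $f^\alpha$. By \eqref{eq:F}, the remaining sources are
\[
J\mathcal G=-\ep^2\chi\bbI1_B+\ep\,O_X(Y+\ep^2M),\qquad (J\mathcal G)'=-\ep^2\chi'\bbI1_B+\ep\,O_X(Y+\ep^2M).
\]
These are of type $f^\flat+\ep f^\sharp$. The term $\Pi^*\Pi u$, added to both sides, is of type $\ep f^\sharp$. Thus $Y\lesssim\ep^2+\int(Y+\ep^2M)$, and Gronwall's inequality finishes the proof.
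\end{proof}

Next we compare $\tih$ with a Newtonian potential. Let $\Delta^{-1}$ be convolution with $-1/(4\pi|x|)$. Let $\vartheta(x)$ be a radial cutoff equal to $1$ for $|x|\le R_0$ and to $0$ for $|x|\geq2R_0$. Let $\zeta=\zeta(\ep x)$ be a radial cutoff to the Fermi chart, equal to $1$ near $\gamma$. If $G\in X$ is supported in the body and $N=\Delta^{-1}G$, then for $j\leq s$
\begin{equation}\label{eq:potential}
\begin{gathered}
|\partial_t^j\nabla_x^lN|+|x|\,\Big|\partial_t^j\nabla_x^l\Big(N+\frac{\int G\,dx}{4\pi|x|}\Big)\Big|\lesssim|x|^{-1-l}\|G\|_X\qquad(|x|\geq R_0),\\
\sum_{l\le2}\|\nabla_x^l(\vartheta N)\|_X\lesssim\|G\|_X .
\end{gathered}
\end{equation}
The first line follows by differentiating $N=-\int_BJG/(4\pi|x-\varphi|)\,dy$. The second follows from the first and Lemma~\ref{lem:elliptic}(b), applied to $\vartheta N$ and to $\partial_i(\vartheta N)$.

\begin{lemma}\label{lem:Newton}
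We have $\|\Pi_w(A^T\nabla_x\tih_{00})\|_X\lesssim\ep^3M$.
\end{lemma}
\begin{proof}
Let $\mu=J^{-1}1_B$ be the image of $dy$ under $\varphi$, and let $N=-\ep^2\chi\Delta^{-1}\mu$. Since $\partial_\tau=\ep\partial_t$ and $Y(\tih)\lesssim\ep^2M$, equations \eqref{eq:htilde} and \eqref{eq:F} give
\[
\partial_i(g^{ij}\partial_j\tih_{00})=-\ep^2\chi\mu+O_X(\ep^3M).
\]
The function $\zeta N$ satisfies the same relation, by \eqref{eq:potential} and because $\bg-\eta=O(\ep|x|)$. Differentiate the difference. For $u=\partial_l(\tih_{00}-\zeta N)=O_X(\ep^2M)$ we get
\[
-\partial_i\big(g^{ij}\partial_ju+O_X(\ep^3M)\big)+\ep^2u=\ep\,O_X(\ep^3M).
\]
Lemma~\ref{lem:elliptic}(b) and \eqref{eq:local} give $\|u\|_{X(B)}\lesssim\ep^3M$. Finally, $\int\mu\nabla N\,dx=\int\mu\,x\times\nabla N\,dx=0$, because $\nabla\Delta^{-1}$ and $x\times\nabla\Delta^{-1}$ are antisymmetric operators.
\end{proof}

\subsection{The body}
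In this subsection $\hg$, $\calE$ and the coefficients in \eqref{eq:calE'} are formed from $w$ and the new metric $\bg+\tih$. By Lemma~\ref{lem:metric}, the bounds \eqref{eq:bounds} still hold. Define $\ell(t)\in\bbR^6$ by
\begin{equation}\label{eq:ell}
\ell'=\Pi_w\big(w''-\ep^{-2}\calE\big),\qquad\ell(t_0)=0 .
\end{equation}
Here $\Pi_w\calE$ means $\calE$ tested against constants and against the fields $\omega\times(y+w)$. The curve $\ell$ is the value of $\Pi_ww'$ predicted by the balance of momentum and angular momentum.

\begin{lemma}\label{lem:ell}
We have $\|\ell\|_{X_+}\lesssim\ep M$.
\end{lemma}
\begin{proof}
By \eqref{eq:Taylor} and \eqref{eq:bounds}, $P^0-v=O_{X_+}(\ep^2M)$. The bound is linear in $M$ because $v$ and $\mathsf s$ are $O_X(\ep)$. Hence
\[
\ep P^{0\prime}=\ep^2(A''y+Aw'')+O_X(\ep^3M),\qquad v\times P^0=O_X(\ep^3M).
\]
Since $\Theta^{\mu j}=O_X(\ep)$, identity \eqref{eq:rot} now gives $\partial_a\varphi\times P^a=O_X(\ep^3M)$. This is the only contribution of $p^a$ to $\Pi_w\calE$. By \eqref{eq:Taylor} and \eqref{eq:Fermi},
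\[
\calF=\ep^2(b-\chi EA)y+\tfrac12\chi\nabla_x\tih_{00}+O_X(\ep^3M).
\]
Altogether,
\[
\ep^2\ell'=-\ep^2\Pi_0\big(A^T(A''+\chi EA-b)y\big)+\tfrac12\chi\Pi_w(A^T\nabla_x\tih_{00})+O_X(\ep^3M).
\]
The first term vanishes by \eqref{eq:Achi} and $\av y=0$. Lemma~\ref{lem:Newton} bounds the second. As $\ell=0$ on $I_0$, integration bounds $\ell$.
\end{proof}

Let $u$ be the solution, vanishing on $I_0$, of
\begin{equation}\label{eq:u}
-\partial_\alpha\big(a^{\alpha\beta}\partial_\beta u-n^\alpha\big)+\Pi_w^*(\Pi_wu-\ell)=f',
\end{equation}
and put $\tilde w=\int_{t_0}^tu\,dt$. The finite rank term makes the equation coercive. It will vanish at a fixed point.

\begin{lemma}\label{lem:body}
We have $\|D\tilde w\|_{X_+}\lesssim\ep\int_{t_0}^tM$ and $\|\underline D\tilde w^\perp\|_X\le C_\lambda\ep^2$.
\end{lemma}
\begin{proof}
By \eqref{eq:bounds}, the coefficients $a^{\alpha\beta}$ differ from their values at $(\eta,0,0)$ by $O_{X_+}(\ep M)$. Moreover $\|n^\alpha\|_{X_+}\lesssim\ep M$ and $\|f\|_{X_+}\lesssim\ep^2M$. Proposition~\ref{prop:lin}, with $f^\flat=\Pi_w^*\ell$ and $f^\sharp=\ep^{-1}f'$, gives the first bound.

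In the rest of the proof constants may depend on $\lambda$. Integrate \eqref{eq:u} in $t$. The term with $\alpha=0$ gives $-\ep(a^{0\beta}\partial_\beta u-n^0)=O_X(\ep^2)$. Since $\partial_qp^a=-a^{a0}=O_X(\ep)$, we have $n^a=O_X(\ep^2)$. Also $a^{a\beta}\partial_\beta u=a_0^{ab}\partial_bu+O_X(\ep^2)$ and $\Pi_w^*-\Pi_0^*=O(\ep)$. Therefore
\[
-\partial_a\big(a_0^{ab}\partial_b\tilde w^\perp+O_X(\ep^2)\big)=\Pi_0^*\kappa(t)+O_X(\ep^2)
\]
for some $\kappa(t)\in\bbR^6$. Testing with rigid motions gives $\kappa=O_X(\ep^2)$. As $\Pi_0\tilde w^\perp=0$, Lemma~\ref{lem:elliptic}(b) gives the second bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:exist}}
We have $1+\int_{t_0}^tM\leq2M/\lambda$. So Lemmas~\ref{lem:metric} and~\ref{lem:body} show that our map preserves $\mathcal B$ if $\lambda$ is large and then $\ep$ is small. The set $\mathcal B$ is nonempty, convex, and compact in the uniform topology.

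The map is continuous. Indeed, along a convergent sequence in $\mathcal B$, interpolation gives uniform convergence of the low order derivatives on each side of $\partial B$. The corresponding $W,\tih,u$ are bounded in the norms above. Their limit points solve the limiting linear problems, whose solutions are unique. Schauder's theorem now gives a fixed point.

At the fixed point, $\tih=h$ and $u=w'$. So \eqref{eq:wave} and \eqref{eq:data} hold. Put $d=\Pi_ww'-\ell$. Since $w'\times w'=0$, we have $(\Pi_ww')'=\Pi_ww''$. Equations \eqref{eq:calE'}, \eqref{eq:u} and \eqref{eq:ell} then say that
\[
\calE'=-\Pi_w^*d,\qquad d'=\ep^{-2}\Pi_w\calE .
\]
This is a linear ordinary differential equation in $H^1(B)^*\times\bbR^6$ with zero data. Hence $\calE=0$, which is \eqref{eq:body}.

The bound on $Y(h)$ gives $g\in W^{2,\infty}$. So $V$ and $W$ are Lipschitz solutions of \eqref{eq:V} near $I\times K'$, and they have the same data on $K_1$. The equation has Lipschitz principal part and bounded lower order coefficients, so the local energy inequality gives $V=W$ near $I\times K$. Thus $V=0$ there for $t\geq0$, and \eqref{eq:reduced} becomes \eqref{eq:Einstein}. \qed

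\section{The Equations of Motion}\label{sec:motion}
From now on $(w,h)$ is the solution of Proposition~\ref{prop:exist}, and $N=\Delta^{-1}F$. We write $\Ev$ for a family of functions of $x$, or of $y\in B$, that is bounded in $L^2$ on bounded sets uniformly in $t$ and $\ep$, and whose odd part tends to zero in those norms for each $t$. The symbol $\Od$ is defined in the same way with the even part. Parity refers to each component as a scalar function. In this section $o(\ep^k)$ denotes a quantity that is uniformly $O(\ep^k)$, and is $o(\ep^k)$ for each $t$.

\begin{proposition}\label{prop:near}
We have $\|h-mH\|_{L^2(\bbT_\ep)}\lesssim\ep^2$. For $|x|\le R_0$,
\[
h=N+mH^R+\rho,\qquad \|\rho\|_{L^\infty}\lesssim\ep^{7/2},\qquad\|\nabla_x\rho\|_{L^6}\lesssim\ep^4 .
\]
If $B=-B$, then $\nabla_x\rho=\ep^4\Od$.
\end{proposition}

\subsection{The field near the body}
We first improve the estimate on the initial interval.

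\begin{lemma}\label{lem:initial}
If $s$ is large enough, then $|h-mH|_3\lesssim\ep^{7/2}$.
\end{lemma}
\begin{proof}
We use the variables $(t,\xi)$. On the body, $\mathcal J=\chi'\partial_t+O(\ep)$. The body has volume $m+O(\ep^4)$ and lies within $O(\ep)$ of $\gamma$. So $\mathcal J-m\chi'\delta_\gamma\partial_t$ is $O(\ep^4)$ as a functional on Lipschitz functions. The functions $h,W$ and their first derivatives are $O(\ep^{5/2})$ in $L^2(\bbT)$. Hence replacing $g$ by $\bg$ in the divergence form of the equation for $W$ causes an error $O(\ep^5)$ in the same sense.

Test the equation for $W-mW^{(1)}$ against the solution of the adjoint background equation with zero data at $t_0$ and a source in $L^1H^2$. This solution is Lipschitz, and we obtain $\|W-mW^{(1)}\|_{L^\infty H^{-2}}\lesssim\ep^4$. We also have $|W-mW^{(1)}|_{s+1}\lesssim\ep^{5/2}$. For large $s$, interpolation gives $|W-mW^{(1)}|_2\lesssim\ep^{7/2}$. By \eqref{eq:data}, the data of $h-mH$ are $O(\ep^{7/2})$ in $\mathbf H^3$. Since $|\calP(h-mH)|_2\lesssim|h|_{s+2}^2\lesssim\ep^5$, the claim follows.
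\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
\textbf{Step 1: an approximate solution.} Let $N_0=m\chi\bbI/(4\pi r)=\ep^2\chi|B|\bbI/(4\pi|x|)$, and put
\[
\hat N=N-(1-\vartheta)N_0,\qquad \rho=h-m(H-\vartheta H^S)-\zeta\hat N .
\]
For $|x|\le R_0$ this is the stated decomposition. By \eqref{eq:F}, $\int F\,dx=-\ep^2\chi|B|\bbI+O_X(\ep^3)$. So \eqref{eq:potential} gives
\begin{equation}\label{eq:Nhat}
|\partial_t^j\nabla_x^l\hat N|\lesssim\ep^2|x|^{-2-l}\qquad\text{for }R_0\le|x|\lesssim\ep^{-1}.
\end{equation}
By \eqref{eq:Fermi}, in the Fermi chart $\ep^2\calP=\Delta_x+\ep^2\mathcal D$. Here $\mathcal D$ is a combination of the operators $\partial_t^j\nabla_x^l$, $j+l\le2$, with coefficients that are $O((1+|x|)^l)$ together with their derivatives. As $\ep\to0$, $\mathcal D$ converges locally to $-\partial_t^2$ plus a sum of terms $\mathsf p_l(x)\nabla_x^l$, where $\mathsf p_l$ is a homogeneous polynomial of degree $l$. This limit preserves parity.

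On the support of $\nabla\vartheta$ we have $mH^S=N_0+\ep^4|B|H_1(t,x)+O(\ep^5)$, and $H_1$ is even. Also $\ep^2m\vartheta\calP H^R=O(\ep^5)$. Therefore
\[
\ep^2\calP\big(m(H-\vartheta H^S)\big)=-[\Delta,\vartheta]N_0+\ep^4G_1,
\]
where $G_1$ is smooth, supported in $|x|\le2R_0$, and converges smoothly to an even function. On the other hand, $\Delta\hat N=F+[\Delta,\vartheta]N_0$. Finally, \eqref{eq:wave} says that $\ep^2\calP h=F+\mathcal Q$. Here $\mathcal Q$ is a sum of terms $h\,\partial^2h$ and $(\partial h,\ep h)^2$, with coefficients that are smooth functions of $(t,\xi,h)$. By \eqref{eq:local}, $\mathcal Q=O_X(\ep^4)$. Thus
\begin{equation}\label{eq:rho}
\ep^2\calP\rho=\ep^4G:=\mathcal Q-\ep^2\mathcal D(\zeta\hat N)-[\Delta,\zeta]\hat N-\ep^4G_1 .
\end{equation}
Since $|x|^{-2}$ is square integrable at infinity, \eqref{eq:potential} and \eqref{eq:Nhat} give $\|G\|_{X^2}\lesssim1$.

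\textbf{Step 2: the remainder.} Lemma~\ref{lem:initial} gives $\|D\rho\|_{X^2}\lesssim\ep^3$ on $I_0$. Apply Proposition~\ref{prop:lin}, with $s=2$ and a cutoff in $I_0$, to \eqref{eq:rho} written in $y$. The source is of type $\ep f^\sharp$, and we obtain $\|D\rho\|_{X^2}\lesssim\ep^3$ on $I$. In particular $\rho$ is $O(\ep^2)$ in $L^2$. So are $m\vartheta H^S$ and $\zeta\hat N$, which proves the first claim.

We also have $\partial_\tau\partial\rho=\ep\partial_t\partial\rho=O(\ep^4)$ in $L^2$. So \eqref{eq:rho} gives $\|\bg^{ij}\partial_i\partial_j\rho\|_{L^2}\lesssim\ep^4$, and hence $\|\nabla_x^2\rho\|_{L^2}\lesssim\ep^4$. The Sobolev inequality gives $\|\rho\|_{L^6}\lesssim\ep^3$ and $\|\nabla_x\rho\|_{L^6}\lesssim\ep^4$. The Gagliardo--Nirenberg inequality then gives $\|\rho\|_{L^\infty}\lesssim\ep^{7/2}$.

\textbf{Step 3: parity.} Let $B=-B$ and fix $t$. By \eqref{eq:F}, $\ep^{-2}F\to-\chi\bbI1_{A(t)B}$ in $L^2$. Writing the pairing with a test function as an integral over $B$ shows that the first two $t$ derivatives converge in distributions. So $\ep^{-2}N$ converges in $H^2_{\rm loc}$ to an even function $N_*$, and its first two $t$ derivatives converge in distributions.

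By Step 2, $\ep^{-2}h\to N_*$ in $H^2_{\rm loc}$ as well. The terms of $\mathcal Q$ with a factor $\ep h$ or a $\tau$ derivative are locally $O(\ep^5)$. Hence $\ep^{-4}\mathcal Q$ tends to a combination of $N_*\nabla^2N_*$ and $\nabla N_*\nabla N_*$ with constant coefficients, which is even. Therefore $G$ converges in distributions to an even limit.

Locally $\mathcal D\rho=O(\ep^3)$, so $\ep^{-4}\Delta\rho$ has the same limit as $G$. The family $\ep^{-4}\nabla_x\rho$ is precompact in $L^2_{\rm loc}$. Each limit point is a curl free field in $L^6(\bbR^3)$ with even divergence. Its even part is curl free and divergence free, hence harmonic, hence zero.
\end{proof}

\begin{lemma}\label{lem:selfforce}
On the body $h_{0i}=O(\ep^3)$. Moreover
\[
\av{\Theta^{\mu\nu}\nabla_xh_{\mu\nu}}=O(\ep^4),\qquad\av{\Theta^{\mu\nu}\varphi\times\nabla_xh_{\mu\nu}}=O(\ep^4).
\]
If $B=-B$, then, with $H^R$ and its derivatives evaluated on $\gamma$,
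\[
\av{h_{0i}}=mH^R_{0i}+o(\ep^3),\qquad\av{\Theta^{\mu\nu}\nabla_xh_{\mu\nu}}=\ep m\nabla_\xi H^R_{00}+o(\ep^4).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Taylor}, $F_{0i}=2\ep^3\chi\varphi_i'+O(\ep^4)$ on the body, since $\sym\nabla w=O(\ep^2)$ makes $\mathsf s=O(\ep^2)$. So $N_{0i}=O(\ep^3)$, and if $B=-B$ then $\ep^{-3}N_{0i}$ converges uniformly to an odd function. With Proposition~\ref{prop:near} this proves both claims on $h_{0i}$.

Let $\mathcal T=J^{-1}\Theta1_B$, so that $\Theta\,dy=\mathcal T\,dx$. Lowering indices with $\eta$, we have
\[
F=-2\ep^2\chi\big(\mathcal T-\tfrac12(\tr_\eta\mathcal T)\eta\big)+F_1,\qquad F_1=O\big(\ep^2(g-\eta)\mathcal T\big)=O(\ep^4).
\]
Trace reversal is a symmetric operation, while $\nabla\Delta^{-1}$ and $x\times\nabla\Delta^{-1}$ are antisymmetric. So the first term of $F$ contributes exactly zero to $\int\mathcal T^{\mu\nu}\nabla N_{\mu\nu}\,dx$ and to $\int\mathcal T^{\mu\nu}x\times\nabla N_{\mu\nu}\,dx$. The gradients of $\Delta^{-1}F_1$, $mH^R$ and $\rho$ are $O(\ep^4)$ in $L^2$ on the body. This proves the two bounds.

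If $B=-B$, then $\mathcal T=\Ev$ and $F_1=\ep^4\Ev$. The gradients of $\Delta^{-1}F_1$ and $\rho$ are then $\ep^4\Od$, and they contribute $o(\ep^4)$. The term $mH^R$ contributes $\ep m\nabla_\xi H^R_{00}+O(\ep^5)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Take $s$ large compared with $n$. Propositions~\ref{prop:exist} and~\ref{prop:near} give the solution and its regularity, and after undoing the scaling they give (i) and (ii). Since $w^\perp=O_X(\ep^2)$ has mean zero, we can write
\begin{equation}\label{eq:phi}
\varphi=Ay+\ep\big(z_\ep+\theta_\ep\times Ay\big)+O_X(\ep^2),\qquad\av\varphi=\ep z_\ep .
\end{equation}
The vectors $z_\ep(t),\theta_\ep(t)$ are bounded in $C^2$ and vanish on $I_0$. Recall that $\mathsf s=O(\ep^2)$. The remainders in \eqref{eq:Taylor} are therefore $O(\ep^3)$ for $P^0$ and $O(\ep^2)$ for $\Theta$.

\textbf{Step 1: the spin and quadrupole force.} Averaging \eqref{eq:body} over $B$ gives $\ep\av{P^0}'=\av\calF$. By \eqref{eq:Taylor} and \eqref{eq:Fermi},
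\begin{equation}\label{eq:PF}
\begin{aligned}
P^0&=\ep\varphi'+\ep^2\chi\sigma(Ay)+\chi h_{0\cdot}+\ep^3\mathsf r_1,\\
\calF&=\ep^2(by-\chi E\varphi)+\ep^3\chi\big((A'y)^j\nabla\sigma_j(Ay)+\nabla\varpi(Ay)\big)\\
&\qquad+\ep^3b_0+\ep^4|B|b_1+\tfrac12\chi\Theta^{\mu\nu}\nabla_xh_{\mu\nu}+\ep^4\mathsf r_2,
\end{aligned}
\end{equation}
with bounded remainders $\mathsf r_1,\mathsf r_2$. Divide the averaged equation by $\ep^3$ and subtract \eqref{eq:zchi}. For $Z_\ep=(z_\ep-z)/(\ep|B|)$ this gives the exact equation
\begin{equation}\label{eq:Zeps}
\Big(Z_\ep'+\frac{\chi}{m}\av{h_{0\cdot}}+\frac{\av{\mathsf r_1}}{|B|}\Big)'+\chi EZ_\ep=\frac{\chi}{2\ep m}\av{\Theta^{\mu\nu}\nabla_xh_{\mu\nu}}+b_1+\frac{\av{\mathsf r_2}}{|B|}.
\end{equation}
All terms vanish on $I_0$. By Lemma~\ref{lem:selfforce}, those not containing $Z_\ep$ are bounded. So $Z_\ep$ is bounded. The center of rest mass is $\ep^2z_\ep=\ep^2z+mZ_\ep$, and (iii) follows.

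From now on $B=-B$. We show that $\mathsf r_1$ and $\mathsf r_2$ are of the form $\Od$.

\textbf{Step 2: the rotation.} Equation \eqref{eq:body} gives
\[
\ep\av{\varphi\times P^0}'=\av{\varphi\times\calF}+\av{\partial_\alpha\varphi\times P^\alpha}.
\]
By \eqref{eq:rot} and $h_{0i}=O(\ep^3)$, the last integrand is a constant multiple of $\ep^3\chi A'y\times\sigma(Ay)$, up to $O(\ep^4)$. This is odd in $y$. The products of $Ay$ with $\sigma(Ay)$, and with the terms of $\calF$ that carry the factor $\ep^3$, are odd too. With Lemma~\ref{lem:selfforce} we obtain
\[
\av{\varphi\times(\varphi''+\chi E\varphi-by)}=\big(O(\ep^2)\big)'+O(\ep^2).
\]
Insert \eqref{eq:phi}. The term of order zero vanishes by \eqref{eq:Achi}, and the terms linear in $z_\ep$ vanish because $\av y=0$. What remains is a linear second order equation for $\theta_\ep$, with zero data and source $(O(\ep))'+O(\ep)$. Its leading term is $\av{Ay\times(\theta_\ep''\times Ay)}$, whose coefficient is the invertible inertia tensor. Hence $\theta_\ep,\theta_\ep'=O(\ep)$, and
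\begin{equation}\label{eq:phi2}
\varphi=Ay+\ep z_\ep+O(\ep^2),\qquad\varphi'=A'y+\ep z_\ep'+O(\ep^2),\qquad\nabla w=O(\ep^2).
\end{equation}

\textbf{Step 3: the strain.} On $B$, both $\ep^{-2}(\mathsf g-\eta)$ and $\ep^{-2}q\otimes q$ converge uniformly to even functions. At $(\mathsf g,q,\nabla w)=(\eta,0,0)$ we have $p^a=\partial_qp^a=0$. Taylor's formula therefore gives $p^a=-a_0^{ab}\partial_bw+\ep^2\Ev$. Also $\ep p^{0\prime}-f=\ep^2\Od$, because its leading terms are linear in $y$ or are multiples of $\nabla N_*(Ay)$. So \eqref{eq:calE} says that $u=\ep^{-2}(w-\av w)$ satisfies
\[
\int_Ba_0^{ab}\partial_bu\cdot\partial_a\psi=\int_B\Ev\cdot\nabla\psi+\Od\cdot\psi\qquad\text{for all }\psi\in H^1(B).
\]
Take for $\psi$ the even part of $u$, which is bounded in $H^1$ by \eqref{eq:phi2}. The right side tends to zero, and the odd part of $u$ drops out of the left side. So $\sym\nabla\psi\to0$ in $L^2$. Thus $\sym\nabla w=\ep^2\Ev$, and all the quantities $\mathsf s$ are $\ep^2\Ev$.

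\textbf{Step 4: the self-force.} The smooth coefficients in the remainders of \eqref{eq:Taylor} converge to functions of $t$ alone. By Step 3, the remainder is therefore $\ep^3\Od$ for $P^0$ and $\ep^2\Ev$ for $\Theta$. In $\calF$ the latter multiplies $\nabla_x\bg=\ep^2\Od$.

By \eqref{eq:phi2}, the other contributions to $\mathsf r_1,\mathsf r_2$ are, up to $O(\ep)$, of two kinds. The next Taylor terms of $\bg$ give homogeneous cubic polynomials in $y$. The shifts by $\ep z_\ep$ and $\ep z_\ep'$ in $\sigma(\varphi)$, $\varphi'^j\nabla\sigma_j(\varphi)$ and $\nabla\varpi(\varphi)$ give linear functions of $y$. Both kinds are odd. Hence $\av{\mathsf r_1}$ and $\av{\mathsf r_2}$ tend to zero boundedly.

By Lemma~\ref{lem:selfforce}, the inhomogeneous terms of \eqref{eq:Zeps} now converge boundedly, for each $t$, to those of \eqref{eq:Zchi}. Integrate both equations twice. Dominated convergence and Gronwall's inequality give $Z_\ep\to Z$ uniformly, which is (iv). \qed

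\end{document}
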